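\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title{The resonances of a star-shaped perfect conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper concerns the number of resonances of modulus at most $r$ for Maxwell's equations outside a perfectly conducting Lipschitz body in $\R^3$. The classical lower bound, which goes back to Lax, Phillips and Beale, has order $r^2$, whereas the count for a ball has order $r^3$. Our main result shows that the order is exactly $r^3$ for every body that is star-shaped with respect to a ball, and hence for every convex body. This order is attained in the dilates of any connected open set joining the real axis to the negative imaginary axis. We also obtain an explicit lower bound in terms of the volume, a comparison theorem for nested conductors, and cubic growth for a dielectric of the same shape at every refractive index $n>1$ with at most one exception.
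\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^3$ be the closure of a non-empty bounded Lipschitz open set, such that $\Omega=\R^3\setminus K$ is connected. We call $K$ a \emph{body}, and write $|K|$ for its volume and $\nu$ for its outer normal. When the body is a perfect conductor, an electric field of frequency $\lambda$ satisfies
\begin{equation}\label{maxwell}
 \curl\curl u=\lambda^2u\quad\text{in }\Omega,\qquad \nu\times u=0\quad\text{on }\partial K.
\end{equation}
The resonances are the complex $\lambda$ for which \eqref{maxwell} has a non-zero outgoing solution. They lie in the lower half-plane.

Our subject is the number of resonances in a large disc. By Weyl's law, the interior of $K$ has about $r^3$ eigenfrequencies of modulus at most $r$, and the same order is expected for the exterior. Lower bounds are the difficult part, because the problem is not self-adjoint and its resolvent can be exponentially large far from any pole.

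The general lower bound for the scalar wave equation was found in 1969 by Lax and Phillips \cite{LP}, who showed that at least $cr^2$ resonances lie on the imaginary axis. Beale \cite{Beale} carried their analysis over to other boundary conditions and to electromagnetic waves. Melrose \cite{Melrose} proved the scalar upper bound $Cr^3$. The gap between these exponents is a long-standing problem, see the introduction of \cite{Ch15}. For Maxwell's equations we are not aware of a published proof of cubic growth for any convex conductor other than the ball, where the variables separate. For shapes such as the cube, individual resonances are computed numerically \cite{GSSW}.

Below we close the gap for a class of conductors that contains all convex ones. On the imaginary axis the scattering matrix has real eigenvalues, and a mean value inequality forces these to cross zero at a definite rate. The scattering determinant therefore cannot stay small there. On the other hand, if resonances were scarce, Weyl's law for an auxiliary cavity would force that determinant to decay like $\exp(-\frac{2}{3\pi}|K||\lambda|^3)$.

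\section{Statement of the results and relation to earlier work}\label{sec:results}

For $\lambda\in\C\setminus\{0\}$, let
\[
 R(\lambda)=(I+\lambda^{-2}\nabla\dv)G_\lambda,\qquad
 G_\lambda f(x)=\int\frac{\e^{i\lambda|x-y|}}{4\pi|x-y|}f(y)\dd y .
\]
This is the continuation of $(\curl\curl-\lambda^2)^{-1}$ from $\im\lambda>0$. A solution of \eqref{maxwell} of locally finite energy is \emph{outgoing} if its extension by zero equals $R(\lambda)j$ for some $j$ of compact support.

Let $\mathrm{L}^2_{\mathrm t}$ be the space of square integrable tangential fields on the unit sphere $\mathbb S^2$. For $\lambda>0$ and $g\in\mathrm{L}^2_{\mathrm t}$, the incident field $\int_{\mathbb S^2}\e^{i\lambda\theta\cdot x}g(\theta)\dd\theta$ produces a scattered field with leading term $|x|^{-1}\e^{i\lambda|x|}(\mathcal F(\lambda)g)(x/|x|)$. The scattering matrix and its determinant are
\[
 S(\lambda)=I+\frac{i\lambda}{2\pi}\mathcal F(\lambda)\qquad\text{and}\qquad s(\lambda)=\det S(\lambda).
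\]
The next lemma is of a standard kind. We prove it in Section~\ref{sec:T}, since the formulas in the proof are needed later.

\begin{lemma}\label{lem:s}
The function $s$ extends meromorphically to $\C\setminus\{0\}$, with no poles in $\im\lambda\geq0$. A point $\lambda$ is a pole if and only if \eqref{maxwell} has a non-zero outgoing solution.
\end{lemma}

We write $\operatorname{Res}(K)$ for the poles of $s$, repeated according to their order. Let $\alpha(\lambda)\in[0,\frac\pi2)$ be the angle between a resonance $\lambda$ and the negative imaginary axis. Set
\[
 N_K(r)=\#\{\lambda\in\operatorname{Res}(K):1\leq|\lambda|\leq r\},\qquad
 \Sigma_K(r)=\sum_{\substack{\lambda\in\operatorname{Res}(K)\\1\leq|\lambda|\leq r}}\frac{\sin3\alpha(\lambda)}{|\lambda|^3}.
\]
Our first theorem places no restriction on the shape. It is proved in Section~\ref{sec:D}.

\begin{theorem}\label{th:sum}
For every body, $N_K(r)=O(r^3)$ and, as $r\to\infty$,
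\begin{equation}\label{sumrule}
 \Sigma_K(r)=\frac{2|K|}{\pi^2}\log r+\frac3\pi\int_1^r\log|s(it)|\frac{\mathrm dt}{t^4}+o(\log r).
\end{equation}
\end{theorem}

For the other results we ask that $K$ should fit loosely inside its own enlargements. Here $B_\delta$ is the closed ball of radius $\delta$ centred at the origin.

\begin{quote}
(H) There exist $\rho>0$ and $k\geq1$ such that, for all $0<h\leq1$, the set $K+B_{\rho h^k}$ is contained in a congruent copy of $(1+h)K$.
\end{quote}

If $K$ is star-shaped with respect to every point of $B_\rho$, then $\frac{x+hy}{1+h}\in K$ for $x\in K$ and $y\in B_\rho$, so (H) holds with $k=1$. This covers all convex bodies, including polyhedra. Condition (H) also holds if $\partial K$ is $\mathrm C^1$ and $(x+\omega\times x)\cdot\nu>0$ on $\partial K$ for a fixed vector $\omega$. Indeed, the flow of this vector field consists of similarities and crosses $\partial K$ transversally. Such bodies can coil like a shell and need not be star-shaped.

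\begin{theorem}\label{th:compare}
Let $K$ satisfy {\rm(H)}, and let $K_1\subset K$ be any body or the empty set. Then
\[
 \Sigma_K(r)\geq\Sigma_{K_1}(r)+\frac{2|K\setminus K_1|}{\pi^2}\log r+o(\log r).
\]
In particular,
\begin{equation}\label{volume}
 \limsup_{r\to\infty}\frac{\#\{\lambda\in\operatorname{Res}(K):1\leq|\lambda|\leq r,\ 0<\alpha(\lambda)<\frac\pi3\}}{r^3}\geq\frac{2|K|}{3\pi^2}.
\end{equation}
\end{theorem}

The right hand side of \eqref{volume} is Weyl's constant for the interior eigenfrequencies of $K$ in $[-r,r]$. Note that the purely imaginary resonances are not counted on the left.

Now replace the conductor by a dielectric of constant refractive index $n>1$. The equation becomes $\curl\curl u=\lambda^2\varepsilon u$ in $\R^3$, where $\varepsilon=n^2$ in $K$ and $\varepsilon=1$ in $\Omega$. Let $N_{K,n}$ and $\Sigma_{K,n}$ be the corresponding counting functions. The following is shown in Section~\ref{sec:diel}.

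\begin{theorem}\label{th:diel}
Let $K$ satisfy {\rm(H)}. For every $n>1$,
\[
 \Sigma_{K,n}(r)=\Sigma_K(r)-\frac{2n^3|K|}{\pi^2}\log r+o(\log r).
\]
Hence $0<\limsup_{r\to\infty}r^{-3}N_{K,n}(r)<\infty$ for all $n>1$, with at most one exception.
\end{theorem}

Our main result determines the order of $N_K(r)$ at all large $r$, and it locates the resonances.

\begin{theorem}\label{th:main}
Let $K$ satisfy {\rm(H)}. Let $U\subset\C$ be a connected open set which meets both the real axis and the negative imaginary axis. There exist $c,r_0>0$ such that
\[
 \#\big(\operatorname{Res}(K)\cap rU\big)\geq cr^3\qquad\text{for all }r\geq r_0.
\]
In particular, $N_K(r)/r^3$ stays between two positive constants as $r\to\infty$.
\end{theorem}

For example, for fixed $\epsilon>0$, every large annulus $r<|\lambda|<(1+\epsilon)r$ contains at least $cr^3$ resonances. We do not know whether (H) can be removed, nor whether the exceptional index in Theorem~\ref{th:diel} ever occurs.

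Most earlier lower bounds concern scalar waves. The count for the ball has cubic asymptotics \cite{St06}, and Stefanov \cite{St99} obtained cubic lower bounds under trapping assumptions. For a class of strictly convex obstacles, Sj\"ostrand and Zworski \cite{SZ99} found bands near the real axis which contain about $r^2$ resonances. Cardoso, Popov and Vodev \cite{CPV} counted the resonances near the real axis for smooth, strictly convex transparent obstacles. Christiansen \cite{Ch06} proved that the order of growth is maximal for many star-shaped obstacles, by pluripotential methods which do not decide the case of a given obstacle. Results for generic potentials are in \cite{DV,Cun}. In even dimensions the sharp lower bound holds for all smooth obstacles \cite{Ch15}, by a mechanism that is absent in $\R^3$.

Several of our tools come from this literature. The monotonicity of the eigenvalues of $S(it)-I$ with respect to the obstacle is due to Lax and Phillips \cite{LP}. Christiansen \cite{Ch14} used it to bound a determinant from below in even dimensions, where there is no crossing of zero to contend with. Comparison with a bounded reference problem is a device of \cite{SZ91}, and rescaled logarithms of determinants are treated as subharmonic functions in \cite{DV}. The step that gives Theorems~\ref{th:compare} and~\ref{th:main} is the quantitative crossing estimate of Section~\ref{sec:axis}. Our notation is collected in the appendix.

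\section{The operator $T(\lambda)$}\label{sec:T}

All the statements above are compatible with dilations. In this section and the next we therefore assume that $K\subset\{|x|<\frac14\}$, and we write $B$ for the open unit ball.

Let $H=\mathrm H(\curl;\R^3)$, with $\|u\|_H^2=\|\curl u\|^2+\|u\|^2$. Let $Y$ be the space of restrictions to $K$ of fields in $H$, with the quotient norm. Its antidual $X$ consists of those $j\in H'$ which annihilate all fields that vanish on $K$. Since $G_\lambda$ maps $\mathrm L^2_{\rm comp}$ to $\mathrm H^2_{\rm loc}$, the formula
\[
 T(\lambda)j=\big(R(\lambda)j\big)\big|_K
\]
defines bounded operators $X\to Y$, holomorphic in $\lambda\neq0$.

For a bounded Lipschitz domain $\mathcal O$, let $A_{\mathcal O}$ be the self-adjoint operator $\curl\curl$ with form domain $\mathrm H_0(\curl;\mathcal O)$. Put $R_B(\lambda)=(A_B-\lambda^2)^{-1}$ and $T_B(\lambda)j=(R_B(\lambda)j)|_K$. Note that $T_B(-\lambda)=T_B(\lambda)$.

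We take two facts about Maxwell's equations from the literature.
\begin{enumerate}
\item[i)] For real $\lambda\neq0$ and $w\in Y$, there is exactly one solution of $\curl\curl u=\lambda^2u$ in $\Omega$ which has locally finite energy, satisfies the Silver--M\"uller radiation condition and has the same tangential trace as $w$. See \cite[Chapter~5]{KH}.
\item[ii)] Let $\varepsilon$ be a measurable function on $\mathcal O$, bounded above and below by positive constants. The positive eigenfrequencies of $\curl\curl u=\lambda^2\varepsilon u$, $u\in\mathrm H_0(\curl;\mathcal O)$, are discrete. Their number up to $r$ is $\frac{r^3}{3\pi^2}\int_{\mathcal O}\varepsilon^{3/2}+o(r^3)$. See \cite{BF}.
\end{enumerate}

\begin{lemma}\label{lem:inv}
The operator $T(\lambda)$ is invertible for $\im\lambda\geq0$, $\lambda\neq0$, and $T_B(\lambda)$ is invertible for $\im\lambda\neq0$. If $\im\lambda>0$ and $|\lambda|\geq1$, both inverses have norm at most $C|\lambda|^3/\im\lambda$.
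\end{lemma}

\begin{proof}
Let $\im\lambda>0$, and let $u$ be $R(\lambda)j$ or $R_B(\lambda)j$. Then $\langle j,u\rangle=\|\curl u\|^2-\lambda^2\|u\|^2$. Multiplying by $\overline\lambda$ and taking imaginary parts gives
\begin{equation}\label{coercive}
 |\langle j,u\rangle|\geq\frac{\im\lambda}{|\lambda|}\big(\|\curl u\|^2+|\lambda|^2\|u\|^2\big).
\end{equation}
Since $j=(\curl\curl-\lambda^2)u$, the bracket is at least $c(1+|\lambda|)^{-2}\|j\|_X^2$. The Lax--Milgram lemma gives invertibility and the bound.

Let $\lambda$ be real. If $T(\lambda)j=0$, then $R(\lambda)j=0$ by the uniqueness in i), so $j=0$. Given $w\in Y$, extend it to $\Omega$ by the solution in i). The resulting field $u$ is radiating and $j=(\curl\curl-\lambda^2)u$ lies in $X$. Hence $u=R(\lambda)j$ and $T(\lambda)j=w$.
\end{proof}

Let $\mathcal N_\lambda$ be the space of $u\in\mathrm L^2(B)^3$ such that $(\Delta+\lambda^2)u=0$. It contains all square integrable solutions of $\curl\curl u=\lambda^2u$ in $B$. Let $\iota:\mathcal N_\lambda\to Y$ be the restriction map. Singular values are denoted by $\sigma_m$.

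\begin{lemma}\label{lem:sing}
Let $Z=Z_1\iota Z_2$, where $Z_1$ and $Z_2$ are bounded. Then the trace norm of $Z$ is at most $C(1+|\lambda|)^3\|Z_1\|\|Z_2\|$. If $\|Z_1\|\|Z_2\|\leq\e^L$ and $L\geq1+|\lambda|$, then
\[
 \sum_m\log\big(1+\sigma_m(Z)\big)\leq CL^3\qquad\text{and}\qquad\sum_m\min\{1,\sigma_m(Z)\}\leq CL^2.
\]
\end{lemma}

\begin{proof}
Interior regularity gives $\|\iota u\|_Y\leq C(1+|\lambda|)\|u\|_{\mathrm L^2(B_{1/2})}$. Expand each component of $u$ in spherical harmonics. The expansion is orthogonal on every centred ball, and the terms of degree $\ell$ have radial part proportional to
\[
 |x|^\ell\prod_{m}\Big(1-\frac{\lambda^2|x|^2}{z_m^2}\Big).
\]
Here the $z_m$ are the positive zeros of $J_{\ell+1/2}$, so $z_m>\ell$ and $\sum z_m^{-2}=(4\ell+6)^{-1}$, see \cite[Chapter~XV]{Watson}. If $\ell\geq2|\lambda|$ and $|x|\leq1$, the modulus of the product lies between $\e^{-\ell/12}$ and $\e^{\ell/12}$. On these terms, restriction from $B$ to $B_{1/2}$ has norm at most $\e^{\ell/6}2^{-\ell}\leq\e^{-\ell/2}$. The terms of degree less than $\ell$ span a space of dimension $3\ell^2$. Thus
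\[
 \sigma_{3\ell^2+1}(\iota)\leq C(1+|\lambda|)\e^{-\ell/2}\qquad\text{for }\ell\geq2|\lambda|.
\]
This gives the trace norm bound. Taking $\ell\geq8L$, we also see that the singular values of $Z$ beyond the first $O(L^2)$ have a bounded sum. Each of the others is at most $C\e^{2L}$.
\end{proof}

All the determinants below are of operator families $I+Z(\lambda)$ which are holomorphic away from poles, and Lemma~\ref{lem:sing} bounds $Z(\lambda)$ locally in trace norm. The determinants are therefore holomorphic there too.

\begin{proof}[Proof of Lemma~\ref{lem:s}]
Define $E(\lambda):\mathrm L^2_{\rm t}\to Y$ and $F(\lambda):X\to\mathrm L^2_{\rm t}$ by
\[
 E(\lambda)g=\int_{\mathbb S^2}\e^{i\lambda\theta\cdot x}g(\theta)\dd\theta\,\Big|_K,\qquad
 F(\lambda)j(\theta)=(I-\theta\theta^{\top})\int\e^{-i\lambda\theta\cdot y}j(y)\dd y.
\]
The operator $E(\lambda)$ factors through $\iota$. The scattered field is $-R(\lambda)T(\lambda)^{-1}E(\lambda)g$, and the far field of $R(\lambda)j$ is $\frac1{4\pi}F(\lambda)j$. Hence
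\begin{equation}\label{Sformula}
 S(\lambda)=I-\frac{i\lambda}{8\pi^2}F(\lambda)T(\lambda)^{-1}E(\lambda).
\end{equation}
The kernel of $G_\lambda-G_{-\lambda}$ is $\frac{i\lambda}{8\pi^2}\int_{\mathbb S^2}\e^{i\lambda\theta\cdot(x-y)}\dd\theta$, so that
\begin{equation}\label{jump}
 T(\lambda)-T(-\lambda)=\frac{i\lambda}{8\pi^2}E(\lambda)F(\lambda).
\end{equation}
By Lemmas~\ref{lem:inv} and~\ref{lem:sing}, $T(\lambda)$ is Fredholm of index zero for all $\lambda\neq0$, and its inverse is meromorphic. From \eqref{Sformula} and \eqref{jump},
\begin{equation}\label{sT}
 s(\lambda)=\det\big(T(\lambda)^{-1}T(-\lambda)\big).
\end{equation}
Thus $s$ is holomorphic for $\im\lambda\geq0$, $\lambda\ne0$, and $s(\lambda)s(-\lambda)=1$. A point $\lambda$ of the lower half-plane is a pole exactly when $s(-\lambda)=0$, that is, when $T(\lambda)j=0$ for some $j\neq0$. This says that $R(\lambda)j$ is a non-zero outgoing solution of \eqref{maxwell}.
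\end{proof}

\section{A cavity determinant and proof of Theorem~\ref{th:sum}}\label{sec:D}

For non-real $\lambda$, let
\[
 D(\lambda)=\det\big(T_B(\lambda)^{-1}T(\lambda)\big).
\]
This function has no zeros in the upper half-plane. Since $T_B$ is even, \eqref{sT} gives
\begin{equation}\label{Ds}
 D(-\lambda)=s(\lambda)D(\lambda).
\end{equation}
So the non-real zeros of $D$ are the resonances, with their multiplicities.

\begin{lemma}\label{lem:growth}
For $\im\lambda>0$ and $|\lambda|\geq1$, both $\log|s(\lambda)|$ and $\big|\log|D(\lambda)|\big|$ are at most
\[
 C\Big(|\lambda|+\log^+\frac1{\im\lambda}\Big)^3.
\]
Moreover, $D(\lambda)\to1$ as $\lambda\to\infty$ in any sector $\im\lambda\geq\epsilon|\lambda|$ with $\epsilon>0$.
\end{lemma}

\begin{proof}
The bound for $s$ follows from \eqref{Sformula} and Lemmas~\ref{lem:inv} and~\ref{lem:sing}. The difference $R_B(\lambda)-R(\lambda)$ maps $X$ into $\mathcal N_\lambda$, and by \eqref{coercive} its norm is at most $C|\lambda|/\im\lambda$. The same two lemmas now bound both
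\[
 D=\det\big(I-T_B^{-1}(T_B-T)\big)\qquad\text{and}\qquad D^{-1}=\det\big(I+T^{-1}(T_B-T)\big).
\]
Let $\chi$ be smooth, equal to $1$ near $\partial B$ and equal to $0$ on $B_{1/2}$. In $B$ we have
\[
 (R_B-R)j=-\chi Rj+R_B(\curl\curl-\lambda^2)(\chi Rj).
\]
In the sector, the explicit kernel of $R$ bounds the right hand side by a power of $|\lambda|$ times $\e^{-\im\lambda/4}\|j\|_X$. Hence $T_B^{-1}(T_B-T)\to0$ in trace norm.
\end{proof}

The next statement is a version of the Weinstein--Aronszajn formula \cite[\S IV.6]{Kato}.

\begin{lemma}\label{lem:real}
The function $D$ is meromorphic near each real $\lambda_0\neq0$. Its order there is
\[
 \dim\ker(A_B-\lambda_0^2)-\dim\ker(A_{B\setminus K}-\lambda_0^2).
\]
\end{lemma}

\begin{proof}
Let $\varphi_1,\dots,\varphi_d$ be an orthonormal basis of $\ker(A_B-\lambda_0^2)$, where $d=0$ is allowed. Write
\[
 R_B(\lambda)j=R^\perp(\lambda)j+\frac1{\lambda_0^2-\lambda^2}\sum_m\langle j,\varphi_m\rangle\varphi_m,
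\]
with $R^\perp$ holomorphic near $\lambda_0$. Put $T^\perp j=(R^\perp j)|_K$ and $\Phi c=\sum c_m\varphi_m|_K$, and consider
\[
 \mathcal T(\lambda)=\begin{pmatrix}T^\perp(\lambda)&\Phi\\ \Phi^*&\lambda^2-\lambda_0^2\end{pmatrix}:X\oplus\C^d\to Y\oplus\C^d.
\]
The Schur complement of the lower right entry is $T_B(\lambda)$. Hence
\begin{equation}\label{schur}
 \det\big((T(\lambda)\oplus I)^{-1}\mathcal T(\lambda)\big)=\frac{(\lambda^2-\lambda_0^2)^d}{D(\lambda)},
\end{equation}
and the left hand side is holomorphic near $\lambda_0$.

Given $(j,c)$, let $u=R^\perp(\lambda_0)j+\sum c_m\varphi_m$. If $\mathcal T(\lambda_0)(j,c)=0$, then $u=0$ on $K$ and $(\curl\curl-\lambda_0^2)u=j$. So $u$ belongs to $\ker(A_{B\setminus K}-\lambda_0^2)$. Conversely, extend an element $u$ of that kernel by zero. Then $j=(\curl\curl-\lambda_0^2)u$ lies in $X$ and annihilates the $\varphi_m$, while $u-R^\perp(\lambda_0)j$ is a combination of them. The two kernels are therefore isomorphic.

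The operator $\mathcal T(\lambda_0)$ is Hermitian and Fredholm. At $\lambda_0$, the derivative of its quadratic form with respect to $\lambda^2$ equals $\|R^\perp(\lambda_0)j\|^2+|c|^2=\|u\|^2$, which is positive definite on the kernel. A Schur reduction to the kernel thus gives a matrix $(\lambda^2-\lambda_0^2)\Gamma+O((\lambda-\lambda_0)^2)$ with $\Gamma>0$. So \eqref{schur} vanishes to order exactly $\dim\ker(A_{B\setminus K}-\lambda_0^2)$.
\end{proof}

We now pass to large scales. Set
\[
 v_r(\lambda)=r^{-3}\log|D(r\lambda)|,\qquad \mu_r=r^{-3}\sum_{\lambda\in\operatorname{Res}(K)}\delta_{\lambda/r},
\]
and
\[
 v_0(\lambda)=\begin{cases}0,&\im\lambda\geq0,\\[2pt]-\frac{2|K|}{3\pi}\im(\lambda^3),&\im\lambda<0.\end{cases}
\]
Let $\tau$ be the measure $\pi^{-2}x^2\dd x$ on the real axis. The jump of the normal derivative of $v_0$ gives the first of the identities
\begin{equation}\label{v0}
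 \Delta v_0=2\pi|K|\tau\qquad\text{and}\qquad v_0(-it)=-\frac{2|K|}{3\pi}t^3\quad(t>0).
\end{equation}

\begin{proposition}\label{prop:limit}
Let $\mathcal A=\{a<|\lambda|<b\}$, where $0<a<b$. Every sequence $r\to\infty$ has a subsequence along which $v_r\to v$ in $\mathrm L^1_{\rm loc}(\mathcal A)$ and $\mu_r\to\mu$ vaguely in $\mathcal A$. Here $v=0$ in the upper half of $\mathcal A$ and
\[
 \Delta(v-v_0)=2\pi\mu\qquad\text{in }\mathcal A.
\]
In the lower half of $\mathcal A$, the function $v$ is subharmonic, the $v_r$ are locally uniformly bounded above, and $\limsup v_r\leq v$ at every point.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:growth} and dominated convergence,
\begin{equation}\label{upperhalf}
 \int_{\mathcal A\cap\{\im\lambda>0\}}|v_r|\longrightarrow0.
\end{equation}
By \eqref{Ds} and the same lemma, $\int_{\mathcal A}v_r^+$ is bounded. Lemma~\ref{lem:real} gives
\[
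 \Delta v_r=2\pi(\mu_r+\beta_r-\gamma_r),
\]
where $\beta_r$ and $\gamma_r$ are defined like $\mu_r$ from the non-zero eigenfrequencies, of both signs, of $B$ and $B\setminus K$. By ii), these measures tend to $|B|\tau$ and $(|B|-|K|)\tau$.

Let $p_r(\lambda)=\int_{\mathcal A}\log|\lambda-z|\dd\gamma_r(z)$. These potentials converge in $\mathrm L^1_{\rm loc}$, and locally uniformly off the real axis. The functions $v_r+p_r$ are subharmonic in $\mathcal A$, and the sub-mean inequality bounds them above on compact sets. By \eqref{upperhalf} they do not tend to $-\infty$. According to \cite[Theorem~4.1.9]{Hor}, a subsequence converges in $\mathrm L^1_{\rm loc}$ to a subharmonic function which dominates its pointwise upper limit. Subtracting $p_r$ and taking Laplacians gives all the assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sum}]
\underline{Step 1}: bounds on one annulus. Let $\mathcal A_0=\{1\leq|\lambda|\leq2\}$. Proposition~\ref{prop:limit}, applied in a larger annulus, shows that
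\begin{equation}\label{three}
 \mu_r(\mathcal A_0)+\int_{\mathcal A_0}|v_r|+\int_1^2|v_r(-it)|\dd t=O(1).
\end{equation}
For the last term we use the Riesz decomposition: near the segment, $v_r$ is a uniformly bounded harmonic function plus the logarithmic potential of a measure of bounded mass. Summing the first term over dyadic annuli gives $N_K(r)=O(r^3)$.

\underline{Step 2}: Green's formula. Write $\lambda=-i|\lambda|\e^{i\vartheta}$. Let $\psi(\vartheta)$ be $2\pi$-periodic, smooth away from $2\pi\mathbb Z$, and equal to $\sin3|\vartheta|$ for $|\vartheta|\leq\frac\pi2$. Let $\eta$ be smooth, with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$. Put
\[
 \phi(\lambda)=\eta(|\lambda|)\big(1-\eta(|\lambda|/r)\big)|\lambda|^{-3}\psi(\vartheta).
\]
Then $\phi$ is continuous, and $\Delta\phi$ is a bounded function plus a bounded density on the negative imaginary axis. Therefore
\begin{equation}\label{green}
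 \sum_z\operatorname{ord}_z(D)\,\phi(z)=\frac1{2\pi}\int\log|D|\,\Delta\phi .
\end{equation}

By \eqref{three}, the resonances contribute $\Sigma_K(r)+O(1)$ to the left hand side. Since $\psi(\pm\frac\pi2)=-1$, Lemma~\ref{lem:real} and ii) show that the real points contribute $-\frac{2|K|}{\pi^2}\log r+o(\log r)$.

On the right hand side, the annuli $1\leq|\lambda|\leq2$ and $r\leq|\lambda|\leq2r$ contribute $O(1)$, again by \eqref{three}. Between them, $\Delta\phi=|\lambda|^{-5}(\psi''+9\psi)$. The upper half-plane contributes $o(\log r)$, by \eqref{upperhalf} on dyadic annuli. In the lower half-plane $\psi''+9\psi=6\delta_0$, which leaves
\[
 \frac3\pi\int_2^r\log|D(-it)|\frac{\mathrm dt}{t^4}.
\]
Finally, $D(-it)=s(it)D(it)$ and $D(it)\to1$. This proves \eqref{sumrule}.
\end{proof}

\section{Proof of Theorems~\ref{th:compare} and \ref{th:main}}\label{sec:axis}

We first give a variational description of $S(it)$. For $g\in\mathrm L^2_{\rm t}$, let
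\[
 Pg(\theta)=g(-\theta)\qquad\text{and}\qquad w_g(x)=\int_{\mathbb S^2}\e^{-\theta\cdot x}g(\theta)\dd\theta.
\]
For a compact set $M\subset\R^3$, define a non-negative compact operator $Q_M$ on $\mathrm L^2_{\rm t}$ by
\begin{equation}\label{Q}
 (Q_Mg,g)=\frac1{8\pi^2}\min\big\{\|u\|_H^2:\ u=w_g\text{ almost everywhere on }M\big\}.
\end{equation}
We claim that
\begin{equation}\label{SQ}
 S(it)=I+PQ_{tK}\qquad\text{for }t>0.
\end{equation}
Indeed, $(PF(it)j,g)=\langle j,E(it)g\rangle$. If $j=T(it)^{-1}E(it)g$ and $u=R(it)j$, this number equals $\|\curl u\|^2+t^2\|u\|^2$. The field $u$ is orthogonal, for this quadratic form, to all fields vanishing on $K$. It therefore minimises the form among extensions of $E(it)g$. The change of variables $x\mapsto tx$ in \eqref{Sformula} now gives \eqref{SQ}.

The non-zero eigenvalues of $PQ_M$ are those of the self-adjoint operator $Q_M^{1/2}PQ_M^{1/2}$. Denote the positive ones by $\kappa^+_m(M)$ and the negative ones by $-\kappa^-_m(M)$. Both sequences $\kappa_m^\pm$ are arranged in non-increasing order, and completed by zeros if necessary. Since $-I\leq P\leq I$, we have $\kappa_m^\pm(M)\leq\sigma_m(Q_M)$. Put
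\[
 \Lambda(M)=\sum_{m,\pm}\log\big(1+\kappa_m^\pm(M)\big).
\]
By \eqref{Sformula} and Lemmas~\ref{lem:inv} and~\ref{lem:sing}, for $t\geq1$,
\begin{equation}\label{count}
 \Lambda(tK)\leq Ct^3\qquad\text{and}\qquad\sum_m\min\{1,\kappa_m^-(tK)\}\leq Ct^2.
\end{equation}

\begin{lemma}\label{lem:gain}
Let $\delta\geq0$. If $M+B_\delta$ is contained in a congruent copy of the compact set $M'$, then
\[
 \kappa_m^\pm(M')\geq\Big(1+\frac{\delta^2}5\Big)\kappa_m^\pm(M)\qquad\text{for all }m.
\]
\end{lemma}

\begin{proof}
\underline{Step 1}: rigid motions. An orthogonal map conjugates $Q_M$ by a unitary operator which commutes with $P$. For a translation by $a$ we have $Q_{M+a}=VQ_MV$, where $V$ is multiplication by $\e^{-\theta\cdot a}$. As $PV=V^{-1}P$, the operators $PQ_{M+a}$ and $PQ_M$ are similar. We may therefore assume that $M+B_\delta\subset M'$.

\underline{Step 2}: the mean value inequality. We show that
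\begin{equation}\label{meanvalue}
 Q_{M'}\geq\Big(1+\frac{\delta^2}5\Big)Q_M.
\end{equation}
This is clear for $\delta=0$. For $\delta>0$, the mean of $w_g$ over $x+B_\delta$ is $bw_g(x)$, where $b$ is the mean of $\cosh y_1$ over $B_\delta$. Thus $b\geq1+\delta^2/10$. Let $u$ be admissible in \eqref{Q} for $M'$, and let $\tilde u(x)$ be $b^{-1}$ times its mean over $x+B_\delta$. Then $\tilde u=w_g$ on $M$ and $\|\tilde u\|_H\leq b^{-1}\|u\|_H$. This gives \eqref{meanvalue}.

\underline{Step 3}: comparison of eigenvalues. If $0\leq Q_1\leq Q_2$, then $Q_1^{1/2}=WQ_2^{1/2}$ for a contraction $W$. Hence
\[
 Q_1^{1/2}PQ_1^{1/2}=W\big(Q_2^{1/2}PQ_2^{1/2}\big)W^*.
\]
By the max--min principle, the $m$th positive eigenvalue for $Q_1$ does not exceed that for $Q_2$. The same holds for the moduli of the negative eigenvalues. Apply this to \eqref{meanvalue}.
\end{proof}

From \eqref{SQ} it follows that
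\begin{equation}\label{split}
 \log|s(it)|=\Lambda(tK)-\Theta(t),\qquad\text{where}\qquad
 \Theta(t)=\sum_m\log\frac{1+\kappa_m^-(tK)}{|1-\kappa_m^-(tK)|}\geq0.
\end{equation}
The term $\Theta$ is large when $S(it)$ has eigenvalues close to zero. Under (H), its mean size is only $O(t^2)$.

\begin{proposition}\label{prop:crossing}
Let $K$ satisfy {\rm(H)}. Then $\int_r^{2r}\Theta(t)\dd t\leq Cr^3$ for all $r\geq1$.
\end{proposition}

\begin{proof}
Write $\kappa_m(t)=\kappa_m^-(tK)$. Let $r\leq t<t'\leq2r$ and $h=(t'-t)/t$. By (H), the set $tK+B_{t\rho h^k}$ lies in a congruent copy of $t'K$. Lemma~\ref{lem:gain} gives
\begin{equation}\label{speed}
 \kappa_m(t')\geq\Big(1+c\Big(\frac{t'-t}r\Big)^{2k}\Big)\kappa_m(t),
\end{equation}
where $c>0$ depends only on $\rho$ and $k$. In particular, each $\kappa_m$ is non-decreasing.

Consider first the indices with $\kappa_m(2r)\leq\frac12$. On $[r,2r]$, each of their terms in $\Theta$ is at most $3\kappa_m(2r)$. By \eqref{count}, together they contribute $O(r^3)$ to the integral.

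There are $O(r^2)$ remaining indices, again by \eqref{count}. For each of them choose $t_m\in[r,2r]$ such that $\kappa_m\leq1$ on $[r,t_m)$ and $\kappa_m\geq1$ on $(t_m,2r]$. Applying \eqref{speed} to the pair $t$ and $\frac12(t+t_m)$, we get
\[
 |1-\kappa_m(t)|\geq c'\Big(\frac{|t-t_m|}r\Big)^{2k}\qquad\text{for }r\leq t\leq2r.
\]
Since $\frac{1+\kappa}{|1-\kappa|}\leq1+\frac2{|1-\kappa|}$, the integral of the $m$th term is at most
\[
 2r\int_0^1\log\Big(1+\frac2{c'y^{2k}}\Big)\dd y=Cr.
\]
Summing over these indices completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Replacing $U$ by a small neighbourhood of a path in $U\setminus\{0\}$, we may assume that $\overline U$ is a compact subset of an annulus $\mathcal A$. Suppose that $\mu_r(U)\to0$ along some sequence $r\to\infty$, and pass to a subsequence as in Proposition~\ref{prop:limit}.

Then $\mu(U)=0$, so $v-v_0$ agrees almost everywhere with a harmonic function in $U$. Since $U$ is open and meets the real axis, it meets the upper half-plane, where $v-v_0$ vanishes. As $U$ is connected, $v=v_0$ almost everywhere in $U$. In the lower half-plane both functions are subharmonic, so there they agree at every point of $U$.

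Choose a compact interval $I\subset(0,\infty)$ of positive length such that $-iI\subset U$. By \eqref{v0},
\begin{equation}\label{negative}
 \int_Iv(-it)\dd t=-\frac{2|K|}{3\pi}\int_It^3\dd t<0.
\end{equation}
On the other hand, \eqref{Ds}, \eqref{split} and Lemma~\ref{lem:growth} give
\[
 v_r(-it)\geq-r^{-3}\Theta(rt)+o(1)
\]
uniformly on $I$. By Proposition~\ref{prop:crossing}, $\int_Ir^{-3}\Theta(rt)\dd t=O(r^{-1})$. The $v_r$ are uniformly bounded above on $-iI$, so Fatou's lemma yields
\[
 \int_Iv(-it)\dd t\geq\limsup\int_Iv_r(-it)\dd t\geq0.
\]
This contradicts \eqref{negative}. Hence $\liminf_{r\to\infty}\mu_r(U)>0$. For the last assertion, take $U=\{\frac12<|\lambda|<1\}$ and use Theorem~\ref{th:sum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:compare}]
Proposition~\ref{prop:crossing} implies $\int_1^\infty\Theta(t)t^{-4}\dd t<\infty$. By \eqref{sumrule} and \eqref{split},
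\begin{equation}\label{sumLambda}
 \Sigma_K(r)=\frac{2|K|}{\pi^2}\log r+\frac3\pi\int_1^r\Lambda(tK)\frac{\mathrm dt}{t^4}+o(\log r).
\end{equation}
For $K_1$ the same formula holds with $\leq$ in place of equality, because $\Theta\geq0$. Lemma~\ref{lem:gain} with $\delta=0$ gives $\Lambda(tK_1)\leq\Lambda(tK)$, and the comparison follows.

Now take $K_1=\varnothing$. The weight $\sin3\alpha$ is at most $1$, and it is positive only for $0<\alpha<\frac\pi3$. If the numerator in \eqref{volume} is at most $ar^3$ for large $r$, partial summation gives $\Sigma_K(r)\leq3a\log r+O(1)$. Hence $3a\geq2|K|/\pi^2$.
\end{proof}

\section{Proof of Theorem~\ref{th:diel}}\label{sec:diel}

Let $q=n^2-1>0$. We repeat the construction with $X=Y=\mathrm L^2(K)^3$ and
\[
 T(\lambda)j=\big(R(\lambda)j\big)\big|_K-\frac j{q\lambda^2},\qquad
 T_B(\lambda)j=\big(R_B(\lambda)j\big)\big|_K-\frac j{q\lambda^2}.
\]
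The scattered field is again $-R(\lambda)T(\lambda)^{-1}E(\lambda)g$. So \eqref{Sformula} and \eqref{jump} remain valid, as does Lemma~\ref{lem:sing}.

\underline{Step 1}: invertibility. For $\im\lambda>0$, the calculation leading to \eqref{coercive} acquires an extra term of the same sign. It gives
\[
 |(T(\lambda)j,j)|\geq\frac{\im\lambda}{q|\lambda|^3}\|j\|^2,
\]
and likewise for $T_B$. Now let $\lambda\neq0$ be real, and let $\Pi$ be the compression to $K$ of the orthogonal projection onto gradient fields. Then $T(\lambda)$ differs from the invertible operator $-\lambda^{-2}(\Pi+q^{-1})$ by an integral operator with kernel $O(|x-y|^{-1})$. So it is Fredholm of index zero.

If $T(\lambda)j=0$, then $F(\lambda)j=0$ by \eqref{jump}, since $T(-\lambda)=T(\lambda)^*$ and $E(\lambda)=F(\lambda)^*$. By Rellich's lemma, $u=R(\lambda)j$ vanishes in $\Omega$. It is then a compactly supported solution of $\curl\curl u=n^2\lambda^2u$ in all of $\R^3$. Hence $u=0$ and $j=0$. Thus Lemma~\ref{lem:inv} holds, and with it Lemmas~\ref{lem:s} and~\ref{lem:growth}.

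\underline{Step 2}: the cavity. In the proof of Lemma~\ref{lem:real}, the kernel of $\mathcal T(\lambda_0)$ now corresponds to the fields with $j=q\lambda_0^2u|_K$. These are the solutions of $\curl\curl u=\lambda_0^2\varepsilon u$ in $\mathrm H_0(\curl;B)$. The derivative of the quadratic form is $\|u\|^2+q^{-1}\lambda_0^{-4}\|j\|^2$, which is still positive. By ii), the limit of $\gamma_r$ becomes $(|B|+(n^3-1)|K|)\tau$. Proposition~\ref{prop:limit} and Theorem~\ref{th:sum} therefore hold with $|K|$ replaced by $(1-n^3)|K|$.

\underline{Step 3}: the imaginary axis. Identity \eqref{SQ} holds with $Q_M$ replaced by $Q_M^q$, where
\[
 (Q^q_Mg,g)=\frac1{8\pi^2}\min_{u\in H}\Big(\|u\|_H^2+q\|u-w_g\|^2_{\mathrm L^2(M)}\Big).
\]
Indeed, before rescaling, the Euler--Lagrange equation says that $u=R(it)j$ with $T(it)j=E(it)g$. The averaging in Lemma~\ref{lem:gain} reduces both terms by at least the factor $b^2$. So that lemma and Proposition~\ref{prop:crossing} carry over. With $\Lambda^q$ defined from $Q^q$, we obtain
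\begin{equation}\label{sumq}
 \Sigma_{K,n}(r)=\frac{2(1-n^3)|K|}{\pi^2}\log r+\frac3\pi\int_1^r\Lambda^q(tK)\frac{\mathrm dt}{t^4}+o(\log r).
\end{equation}

\underline{Step 4}: comparison with the conductor. Clearly $Q_M^q\leq Q_M$. For a converse, let $\chi(x)=(1-\operatorname{dist}(x,M))_+$. Since $\Delta w_g=w_g$, integration by parts gives
\[
 \|\chi w_g\|_H^2\leq\|\nabla(\chi w_g)\|^2+\|\chi w_g\|^2=\big\||\nabla\chi|\,w_g\big\|^2\leq\|w_g\|^2_{\mathrm L^2(M+B_1)}.
\]
Also, $|w_g|^2\leq(1+q^{-1})(|u|^2+q|u-w_g|^2)$ for every $u$. Taking $\delta=\sqrt{5/q}$ and using \eqref{meanvalue} for $Q^q$, we find
\[
 Q_M\leq(1+q^{-1})Q^q_{M+B_1}\leq Q^q_{M+B_{1+\delta}}.
\]
Fix $h\in(0,1]$. For large $t$, condition (H) places $tK+B_{1+\delta}$ in a congruent copy of $(1+h)tK$. Consequently
\[
 \Lambda^q(tK)\leq\Lambda(tK)\leq\Lambda^q\big((1+h)tK\big).
\]
By \eqref{count} and a change of variables, the integrals in \eqref{sumLambda} and \eqref{sumq} differ by at most $Ch\log r+O(1)$, with $C$ independent of $h$. As $h$ is arbitrary, the identity in the theorem follows.

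Finally, $N_{K,n}(r)=O(r^3)$ by Step~2. If $N_{K,n}(r)=o(r^3)$, then $\Sigma_{K,n}(r)=o(\log r)$, and so $\Sigma_K(r)/\log r\to2n^3|K|/\pi^2$. This can hold for at most one value of $n$. \qed

\appendix
\section{List of symbols}

\begin{center}\small
\begin{tabular}{|l|l|l|}
\hline
Symbol & Meaning & Introduced in\\
\hline
$S,\ s$ & scattering matrix and its determinant & Section~\ref{sec:results}\\
$N_K,\ \Sigma_K$ & plain and weighted resonance counts & Section~\ref{sec:results}\\
$T,\ T_B$ & resolvents of $\R^3$ and $B$, restricted to $K$ & Section~\ref{sec:T}\\
$D$ & $\det(T_B^{-1}T)$ & Section~\ref{sec:D}\\
$v_r,\ \mu_r$ & rescaled $\log|D|$ and resonance measure & Section~\ref{sec:D}\\
$Q_M,\ P$ & factors in $S(it)=I+PQ_{tK}$ & \eqref{Q}, \eqref{SQ}\\
$\pm\kappa^\pm_m(M)$ & eigenvalues of $PQ_M$ & Section~\ref{sec:axis}\\
$\Lambda,\ \Theta$ & terms in $\log|s(it)|=\Lambda(tK)-\Theta(t)$ & \eqref{split}\\
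\hline
\end{tabular}
\end{center}

\end{document}
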